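\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\title[Triple product $L$-functions on the critical line]{Level aspect subconvexity for triple product $L$-functions on the critical line}
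\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over any number field, we prove a subconvexity bound in the level aspect for triple product $L$-functions at every point of the critical line, with no condition on the product of the central characters. The varying conductor, of norm $N$, is required to have a suitable squarefree factor of norm between $N^{4/11+\eta}$ and $N^{1/2}$. It may, for instance, be a product of two primes. The bound holds for $\GL_4\times\GL_2$ with any fixed cusp form on $\GL_4$. For prime conductors it yields subconvexity for the product of two quadratic twists.
\end{abstract}
\maketitle

\section{Introduction}

Let $\pi_1,\pi_2,\pi_3$ be unitary cuspidal automorphic representations of $\GL_2$ over a number field $F$. Keep $\pi_1$ and $\pi_2$ fixed, and let $\pi_3$ vary, with bounded archimedean components and with conductor $\fn$ of norm $N$. For bounded $t$, the convexity bound for the triple product $L$-function reads
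\[
L(\tfrac12+it,\pi_1\times\pi_2\times\pi_3)\ll N^{1+\epsilon}.
\]
The subconvexity problem asks for an exponent smaller than $1$.

The established approach goes through Ichino's formula \cite{Ich}, which expresses the central value as the square of a trilinear period. Venkatesh \cite{Ven} bounded this period by amplification and mixing. Together with Woodbury's local computations \cite{Woo}, this settled the case of prime $\fn$. Hu \cite{Hu} then obtained the bound $N^{1-1/12}$ for all conductors. Later work lets several of the representations vary \cite{HMN}, recasts the argument as a spectral reciprocity \cite{Miao}, and reaches the Weyl exponent in the archimedean aspect \cite{BJN} and for cubic level \cite{MZ}. All these results need two hypotheses:
\begin{enumerate}
\item $t=0$;
\item the product of the three central characters is trivial.
\end{enumerate}
Without them there is no trilinear period, and the $L$-value is no longer non-negative.

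We remove both hypotheses, in exchange for a factorization of the conductor. Suppose that $\fn=\fc\fq$, where $\fq$ is squarefree and prime to $\fc$, and the central character of $\pi_3$ is unramified at $\fq$. The ramification at $\fc$ is arbitrary. If the norm $q$ of $\fq$ satisfies $N^{4/11}\le q\le N^{1/2}$, we prove that
\begin{equation}\label{main}
L(\tfrac12+it,\pi_1\times\pi_2\times\pi_3)\ll N^{1+\epsilon}\Big(\frac{N^4}{q^{11}}\Big)^{\delta}
\end{equation}
with an absolute constant $\delta>0$. For squarefree $\fn$ and unramified central character, this is a power saving as soon as $\fn$ has one divisor of norm between $N^{4/11+\eta}$ and $N^{7/11-\eta}$. We deduce \eqref{main} from Theorem \ref{thmmain}, which gives the same bound for $L(\frac12+it,\Pi\times\pi_3)$, where $\Pi$ is any fixed cuspidal representation of $\GL_4$. Neither self-duality nor the Ramanujan conjecture is assumed.

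This falls short of a solution for all conductors: \eqref{main} says nothing when $\fn$ is prime. Nor does it improve the known exponent when (1) and (2) hold. However, the theorem is valid over every number field and includes the endpoint $q=N^{1/2}$. It can therefore be applied over a quadratic extension in which a prime $\fn$ splits. If $\xi$ is the character of that extension, we obtain in Corollary \ref{corprime} the subconvexity bound
\[
L(\tfrac12+it,\Pi\times\pi_3)\,L(\tfrac12+it,\Pi\times\pi_3\otimes\xi)\ll N^{2-\delta}.
\]

The closest published results known to us that use no positivity concern $\GL_3\times\GL_2$. They are the hybrid level bound of Kumar, Munshi and Singh \cite{KMS}, and Munshi's bound for level $p^j$ with $j\ge2$ \cite{Mun}. Levels with two prime factors occur in the second moment estimate of \cite{KMP}. In degree eight, Chandee and Li \cite{CL} bound the eighth moment of $\GL_2$ $L$-functions over $\Gamma_1(N)$. This is the Eisenstein analogue of a $\GL_4\times\GL_2$ second moment, and for a single form it corresponds exactly to convexity.

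Our proof writes the $\GL_4\times\GL_2$ Rankin--Selberg integral as the inner product of a vector in $\Pi$ with a Poincar\'e series. The terms of this series are indexed by nilpotent matrices $n$ of rank one. Grouping them by the row space of $n$ and applying the triangle inequality recovers the convexity bound. At the primes dividing $\fq$ we build the test vector from a Radon transform on a finite Grassmannian. With this choice, the term attached to $n$ is an eigenfunction, with nontrivial character, of a group of transvections modulo $\fq$. Two such eigenfunctions in general position are almost orthogonal, by Weil's bound for Kloosterman sums, and this gives the saving.

Several ingredients are borrowed. Bounding a period through translated test vectors follows \cite{Ven,MV,Hu}. Amplifying on the larger group and estimating the geometric side is the method of \cite{IS,Nel,HN}, and Rankin--Selberg theory is used to control the cusp in \cite{Nel}. Our auxiliary prime $\fr$ plays a role like that of the conductor lowering modulus in Munshi's delta method.

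Section 2 collects the tools. Section 3 bounds the global period, and Section 4 constructs the test vectors and evaluates the local integrals. Section 5 combines the two. The appendix proves the estimate for the mass near the cusps that is used in Section 3.

\section{Notations and preliminary results}

\subsection{Basic notations}
Let $d=[F:\mathbb Q]$, let $\A$ be the adele ring of $F$, and let $\psi$ be the standard character of $F\backslash\A$. At a prime $\fp$ we write $O$ for the local ring, $\varpi$ for a uniformizer and $p$ for the norm.

Throughout, $\Pi$ is a fixed unitary cuspidal representation of $G=\GL_4$, and $\pi$ is a unitary cuspidal representation of $\GL_2$ with conductor $\fn=\fc\fq$ as in the introduction. Its norm is $N=cq$. Implied constants may depend on $F$, $\Pi$, $\epsilon$ and an upper bound for the archimedean conductor of $\pi$. Exponents written $O(1)$ are absolute, and $\epsilon$ may change from line to line.

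Fix a finite set $\Sigma$ of places which contains the archimedean places and those where $\Pi$ or $\psi$ ramifies, and whose primes generate the class group. We assume that $\fq$ is prime to $\Sigma$. At finite places $\GL_m(O)$ and $O$ have volume $1$, and we ignore constants arising from the normalization of global measures. Put $K_\fp=\GL_4(O)$ and $[G]=Z(\A)G(F)\backslash G(\A)$, where $Z$ is the center.

The group $G$ acts on row vectors, with standard basis $e_1,\dots,e_4$. Let $E_{ij}$ be the matrix units, and let $\mathrm N_m\subset\GL_m$ be the upper unipotent group. We embed $H=\GL_2$ and $\GL_3$ in the upper left corner of $G$, and put
\[
U=\{1+u_1E_{14}+u_2E_{24}+u_3E_{34}\},\qquad X=\{1+x_1E_{13}+x_2E_{23}\},\qquad S=UH.
\]
We identify elements of $U$ and $X$ with column vectors. The group $S$ centralizes $E_{34}$, and its left Haar measure at $s=uh$ is $ds=|\det h|^{-1}du\,dh$.

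\subsection{Integral representation}
For $\varphi\in\Pi$ and $f\in\pi$, the integral
\begin{equation}\label{RS}
I(z,\varphi,f)=\int_{H(F)\backslash H(\A)}\int_{U(F)\backslash U(\A)}\varphi(uh)\overline{\psi(u_3)}f(h)|\det h|^{z-1}\,du\,dh
\end{equation}
is entire in $z$. For factorizable vectors and large $\Re z$ it is the product of the local integrals
\[
\Psi_v(z)=\int_{\mathrm N_2(F_v)\backslash H(F_v)}W_{\varphi_v}(h)W_{f_v}(h)|\det h|^{z-1}dh,
\]
where the Whittaker functions are taken with respect to $\psi$ and $\overline\psi$. For normalized unramified data, $\Psi_v(z)=L_v(z,\Pi\times\pi)$. See \cite{JPSS,Cog}. Global $L$-functions below do not include archimedean factors.

\subsection{Hecke operators}
For a prime $\fl\notin\Sigma$ of norm $\ell$, let $T_\fl$ be $\ell^{-3/2}$ times the characteristic function of $K_\fl\diag(\varpi,1,1,1)K_\fl$. Let $a_\fl$ be its eigenvalue on the spherical vector of $\Pi_\fl$. Then $a_\fl\ll\ell^{1/2-1/17}$ by \cite{LRS}. The prime number theorem for $L(z,\Pi\times\tilde\Pi)$, together with Hypothesis H as proved in \cite{Jiang}, gives
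\begin{equation}\label{PNT}
\sum_{M\le\ell\le2M}|a_\fl|^2\gg M/\log M\qquad(M\to\infty).
\end{equation}
The Hecke eigenvalues of $\pi$ satisfy $\sum_{\ell\le 2M}|\lambda_\pi(\fl)|^2/\ell\ll(MN)^\epsilon$.

\subsection{Heights}
Let $\|\cdot\|$ be the product of the standard local norms. For $g\in\GL_m(\A)$ and a subspace $P\subset F^m$ with basis $y_1,\dots,y_j$, define
\[
\Ht_g(P)=\|y_1g\wedge\dots\wedge y_jg\|\,|\det g|^{-j/m}.
\]
This is invariant under right translation of $g$ by the center and by the standard maximal compact subgroup. From now on, except as a subscript for local data, $v$ denotes a line and $w$ a hyperplane. We use the same letters for a row vector spanning $v$ and a column vector annihilating $w$. Then $\Ht_g(w)=\|g^{-1}w\|\,|\det g|^{1/m}$. Let $\lambda(g)=\min_v\Ht_g(v)\ll1$.

By reduction theory, every $g$ is equivalent under $\GL_m(F)$ and the center to a \emph{reduced} element $\diag(t_1,\dots,t_m)\omega$. Here the $t_i$ are positive reals with product $1$, embedded diagonally at the archimedean places, and $\omega$ lies in a fixed compact set and belongs to $\GL_m(O)$ outside $\Sigma$. For reduced $g$ we have $\lambda(g)\asymp\min|t_i|_\A$ and
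\begin{equation}\label{distort}
\Ht_g(P)\gg\lambda(g)^{\dim P}\Ht_1(P)\ge\lambda(g)^{\dim P}.
\end{equation}

\begin{lem}\label{count}
The number of lines with $\Ht_g(v)\le T$ is $O(T^4\lambda(g)^{-3})$ if $m=4$ and $T\ge1$. It is $O(1+T^2)$ if $m=2$ and $T>0$.
\end{lem}
\begin{proof}
Take $g$ reduced. By the unit theorem, such a line has an integral generator whose $i$-th coordinate is $O((T/|t_i|_\A)^{1/d})$ in every embedding. There are thus $O(\prod_i(1+T/|t_i|_\A))$ lines, which gives the first claim. If $m=2$, either $\max|t_i|_\A\ll T$ and the product is $O(T^2)$, or one coordinate must vanish and there is at most one line.
\end{proof}

The next proposition is proved in the appendix.

\begin{prop}\label{cusp}
Let $\phi$ be a factorizable vector in $\Pi$ (with $m=4$) or in $\pi$ (with $m=2$), fixed by a principal congruence subgroup whose level has norm $\ll N^{O(1)}$. Assume that $\phi_\infty$ is a fixed smooth vector if $m=4$, and a fixed element of $C_c^\infty(F_\infty^\times)$ in the Kirillov model if $m=2$. Then
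\[
\int_{[\GL_m]}|\phi(g)|^2\sum_v\Ht_g(v)^{-m(1+\epsilon)}\,dg\ll N^{O(\epsilon)}\|\phi\|^2 .
\]
\end{prop}

\subsection{Bounds for Bessel functions}

\begin{lem}\label{bessel}
Let $\rho$ be a finite-dimensional unitary representation of $\GL_4(\mathbf k)$, where $\mathbf k$ is a field with $p$ elements. Let $n,n'$ be nilpotent matrices of rank one with $\tr(nn')\ne0$. Let $\mathsf P,\mathsf P'$ be the projections onto eigenspaces of the groups $1+\mathbf kn$ and $1+\mathbf kn'$, for nontrivial characters. Then $\|\mathsf P\mathsf P'\|\le2p^{-1/2}$.
\end{lem}
\begin{proof}
Write $n=wv$ and $n'=w'v'$, so that $\tr(nn')=(vw')(v'w)$. Then $\mathbf k^4$ is the direct sum of $\langle v,v'\rangle$ and the common annihilator of $w$ and $w'$. Our two groups are therefore opposite unipotent subgroups of a copy of $\GL_2(\mathbf k)$, and we may pass to an irreducible representation of that group. There both projections have rank at most one. If they are nonzero, $\|\mathsf P\mathsf P'\|$ is the absolute value of the Bessel function at a point of the big cell. Up to a factor of modulus one, this value is
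\[
p^{-1}\sum_{x\in\mathbf e,\ \mathrm{Nm}(x)=a}\theta(x)\chi(\mathrm{Tr}\,x),
\]
where $\mathbf e/\mathbf k$ is a quadratic \'etale algebra, $a\ne0$, $\theta$ is a multiplicative character and $\chi$ is a nontrivial additive character \cite{CS}. By Weil's bound the sum is at most $2p^{1/2}$.
\end{proof}

\section{Upper bound for the global period integral}

We use vectors $\varphi^\sharp=\otimes\varphi_v^\sharp\in\Pi$ and $f=\otimes f_v\in\pi$ which will be constructed in Section 4. In this section only the following properties matter.
\begin{enumerate}
\item[(i)] For $\fp\mid\fq$, $f_\fp$ is the newvector, and $\varphi^\sharp_\fp$ is fixed by the common stabilizer $C_\fp$ of the lattices
\[
\Lambda_0=\langle\varpi e_1,e_2,e_3,\varpi^{-1}e_4\rangle,\qquad\Lambda_2=\langle e_1,e_2,\varpi^{-1}e_3,\varpi^{-1}e_4\rangle.
\]
Its norm is $O(1)$ times that of the normalized spherical vector.
\item[(ii)] For any other prime $\fp$, let $j=\operatorname{ord}_\fp\fc$. Put $g_\fp=1+\varpi^{-j}E_{23}$ if $j\ge1$, and $g_\fp=1$ if $j=0$. Then $\varphi_\fp^\sharp=\Pi(g_\fp)\varphi_\fp^\circ$, where $\varphi_\fp^\circ$ is the normalized spherical vector if $\fp\notin\Sigma$, and a fixed vector otherwise. The vector $f_\fp$ has the same norm as the normalized newvector, and is fixed by the principal congruence subgroup of level $\fp^j$.
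\item[(iii)] $\varphi_\infty^\sharp$ is a fixed smooth vector, and $f_\infty$ is a fixed test function in the Kirillov model.
\end{enumerate}
In particular $\|\varphi^\sharp\|,\|f\|\ll N^\epsilon$. Fix a non-negative $\alpha\in C_c^\infty(\mathbb R_{>0})$ with $\int\alpha(y)d^\times y=1$. For $Y>0$ put
\[
e(uh)=\overline{\psi(u_3)}f(h)\alpha(Y|\det h|)|\det h|^{1/2},\qquad J(Y)=\int_{S(F)\backslash S(\A)}e(s)\varphi^\sharp(s)\,ds.
\]

\begin{prop}\label{global}
There is an absolute $\delta_0>0$ with the following property. Suppose that $q\le c$. Put $\Delta=q^{11}/N^4$ and $B=\Delta^{\delta_0}$, and suppose that $B\ge N^\epsilon$. Then for $N^2/B\le Y\le N^2B$,
\[
|J(Y)|^2\ll qc^{-2}N^{2+\epsilon}B^{-1}.
\]
\end{prop}

The proof occupies the rest of the section. We may take $N$ large.

\subsection{The Poincar\'e series}
Choose a prime $\fr\notin\Sigma$, not dividing $\fn$, of norm
\[
r\asymp B(c/q)^{2/3}.
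\]
Put $M=B^{80}$, and let $\cL$ be the set of primes $\fl\notin\Sigma$ with $\fl\nmid\fn\fr$ and $M\le\ell\le2M$. By \eqref{PNT}, $A=\sum_{\cL}|a_\fl|^2\gg M/\log M$. Since $\Delta\le q^3$, we can choose $\delta_0$ so small that every factor $M^{O(1)}$ below is at most $\Delta^{1/6}\le q^{1/2}$.

At each prime we choose an element $g_\fp$ and a compact open subgroup $C_\fp\subset g_\fp K_\fp g_\fp^{-1}$ fixing $\varphi_\fp^\sharp$.
\begin{itemize}
\item For $\fp\mid\fq$, take $g_\fp=\diag(\varpi^{-1},1,1,\varpi)$, with $C_\fp$ as in (i).
\item For $\fp=\fr$, reset $g_\fp=\diag(1,1,1,\varpi)$, and take $C_\fp=K_\fp\cap g_\fp K_\fp g_\fp^{-1}$.
\item Elsewhere keep $g_\fp$ from (ii), and let $g_\fp^{-1}C_\fp g_\fp$ be the stabilizer of $\varphi_\fp^\circ$ in $K_\fp$.
\end{itemize}
By the theorem of Dixmier and Malliavin \cite{DM} and linearity, we may assume that $\varphi_\infty^\sharp=\Pi(\kappa_\infty)\varphi_\infty$, with fixed $\kappa_\infty\in C_c^\infty(G(F_\infty))$ and fixed smooth $\varphi_\infty$. Define
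\[
\varphi=\varphi_\infty\otimes\bigotimes_\fp\Pi(g_\fp^{-1})\varphi_\fp^\sharp,\qquad
\kappa=\kappa_\infty\otimes\Big(\frac1A\sum_{\fl\in\cL}\overline{a_\fl}\,T_\fl\Big)\otimes\bigotimes_{\fp\notin\cL}\frac{1_{C_\fp g_\fp}}{\vol C_\fp}.
\]
Then $\Pi(\kappa)\varphi=\varphi^\sharp$ and $\|\varphi\|\ll N^\epsilon$. Let $\Omega$ be the support of $\kappa$. We now integrate $\kappa$ over $Z(\A)$ against the central character of $\Pi$, keeping the same name, and put
\[
\Phi(g)=\int_{S(\A)}e(s)\kappa(s^{-1}g)\,ds.
\]
This function is left $S(F)$-invariant and satisfies $\Phi(ug)=\overline{\psi(u_3)}\Phi(g)$ for $u\in U(\A)$. It is supported in the set
\[
\mathcal D=Z(\A)\,\{uh:\alpha(Y|\det h|)\neq0\}\,\Omega.
\]
Unfolding gives
\begin{equation}\label{unfold}
J(Y)=\int_{[G]}\varphi(g)\sum_{\gamma\in Z(F)S(F)\backslash G(F)}\Phi(\gamma g)\,dg.
\end{equation}
Let $\mu(g)$ be the number of $x\in X(F)$ with $xg\in\mathcal D$.

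\begin{lem}\label{energy}
We have
\[
\cE:=\int_{Z(\A)S(F)\backslash G(\A)}\mu|\Phi|^2\ll N^\epsilon\frac{q^5r^3}{c^2M}.
\]
\end{lem}

\begin{proof}
We first omit the weight $\mu$. With $\kappa^{(2)}(s)=\int_{Z\backslash G}\kappa(g)\overline{\kappa(s^{-1}g)}dg$, we have
\[
\|\Phi\|^2=\int_{S(F)\backslash S(\A)}\int_{S(\A)}e(s)\overline{e(ss')}\kappa^{(2)}(s')\,ds'\,ds.
\]
For fixed $s'=u'h'$, the integral over $s$ is $O(\|f\|^2|\det h'|^{1/2})$ by Cauchy--Schwarz. The archimedean places contribute $O(1)$ to the integral over $s'$. Elements of $S$ have the eigenvalue $1$, so a prime $\fp\notin\cL$ contributes $\vol(S\cap C_\fp)/\vol(C_\fp)$, up to a constant when $\fp\in\Sigma$. This ratio is $O(1)$ at the primes of $\Sigma$ not dividing $\fc$, and is $1$ at all other primes, with three exceptions.
\begin{itemize}
\item If $\fp\mid\fq$, then $uh\in C_\fp$ means that $h\in\GL_2(O)$, $h_{21}\in\varpi O$, $u_1,u_2\in\varpi^{-1}O$ and $u_3\in O$. As $\vol C_\fp\asymp p^{-4}$, the ratio is $O(p^5)$.
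\item If $\fp=\fr$, the ratio is $O(r^3)$.
\item If $\fp^j\,\|\,\fc$ with $j\geq1$, then $h\in\GL_2(O)$ has second column congruent to ${}^t(0,1)$ modulo $\varpi^j$, and $u$ lies in a set of volume $1$. The ratio is $O(p^{-2j})$.
\end{itemize}
The product of these factors is $O(N^\epsilon q^5r^3c^{-2})$.

It remains to treat the terms $(\fl,\fl')$ of the amplifier. If $\fl=\fl'$, the local kernel is $O(1_{K_\fl})$ plus $\ell^{-3}$ times the characteristic function of $K_\fl\diag(\varpi,1,1,\varpi^{-1})K_\fl$, modulo the center. Suppose that a scalar multiple $zuh$ lies in this double coset. The lower right $2\times2$ minors of this matrix and of its inverse show that $z$ is a unit. So $\det h$ is a unit, and $\varpi uh$ is integral of rank one modulo $\varpi$. Either $h\in\GL_2(O)$ and $u$ lies in a set of volume $\ell^3$, or $h$ lies in a set of volume $\ell^2+\ell$ and, given $h$, $u$ lies in a set of volume $\ell$. The local factor is thus $O(1)$.

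If $\fl\ne\fl'$, we carry out the integrals at these two primes first. The restriction of $T_\fl$ to $S$ is supported on integral $uh$ with $|\det h|=\ell^{-1}$. It multiplies $e$ by $\lambda_\pi(\fl)\ell^{-1/2}$ and replaces $Y$ by $Y/\ell$. At $\fl'$ we get the adjoint of the corresponding operator. Altogether the amplifier contributes
\[
\ll A^{-2}\Big(\sum_{\cL}|a_\fl|^2+\Big(\sum_\cL|a_\fl\lambda_\pi(\fl)|\ell^{-1/2}\Big)^2\Big)\ll N^\epsilon M^{-1}.
\]
This proves the required bound for $\|\Phi\|^2$.

Next we estimate $\mu-1$. Suppose that $g\in Z(\A)s\Omega$ with $s=uh$, and that $xg\in Z(\A)s'\Omega$. Then $m=s^{-1}x^{-1}s'$ lies in $Z(\A)\Omega\Omega^{-1}$ and in $X(\A)S(\A)$, and ${}^t(m_{13},m_{23})=-h^{-1}x$. The local conditions on these two entries are as follows. At $\fp\mid\fq$ we have $m_{13}\in\varpi^{-1}O$ and $m_{23}\in O$. At $\fp^j\,\|\,\fc$ both lie in $\varpi^{-j}O$. At the other primes they are integral, except for at most two primes of $\cL$, where they lie in $\varpi^{-2}O$. At infinity they are bounded.

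Let $b=\diag(b_1,b_2)$, with finite ideles $b_1,b_2$ generating $(\fc\fq)^{-1}$ and $\fc^{-1}$. We have shown that $(hb)^{-1}x$ lies in one of $M^{O(1)}$ adelic balls of radius $O(M^{O(1)})$. On a given line, the number of nonzero $x$ in such a ball is $O(M^{O(1)}/\|(hb)^{-1}x\|)$. This number is an integer, so the bound may be raised to the power $2+2\epsilon$. Since $|\det hb|\asymp c^2q/Y\le B/q$, we obtain
\[
\mu(g)-1\ll M^{O(1)}q^{-1}\sum_{v\subset F^2}\Ht_{hb}(v)^{-2-2\epsilon}.
\]
The volume computations above also give
\[
\sup_g\int_{S(\A)}|\kappa(s^{-1}g)|\,ds\ll N^\epsilon M^{O(1)}q^5r^3c^{-2},\qquad\int_{Z\backslash G}|\kappa|\ll M^{O(1)}.
\]
Apply Cauchy--Schwarz to the integral defining $\Phi$, and then Proposition \ref{cusp} to $\pi(b^{-1})f$. This yields
\[
\int(\mu-1)|\Phi|^2\ll N^\epsilon M^{O(1)}q^{-1}\cdot q^5r^3c^{-2},
\]
which suffices.
\end{proof}

To a coset $\gamma$ in \eqref{unfold} attach the nilpotent matrix $n=\gamma^{-1}E_{34}\gamma$. Its row space is a line $v(n)$, contained in the hyperplane $w(n)=\{y:yn=0\}$. Summing over the cosets with a given $n$, define
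\[
\Phi_n(g)=\sum_{\gamma\mapsto n}\Phi(\gamma g),\qquad m_n(g)=\sum_{\gamma\mapsto n}(\mu|\Phi|^2)(\gamma g),\qquad\Phi_v=\sum_{v(n)=v}\Phi_n.
\]
Thus $\int_{[G]}\sum_nm_n=\cE$. Let $U_v$ be the unipotent radical of the stabilizer of $v$, with $U_v(F)\backslash U_v(\A)$ of volume $1$.

\begin{lem}\label{orth}
For any set $\mathcal S$ of matrices $n$ with $v(n)=v$,
\[
\int_{U_v(F)\backslash U_v(\A)}\Big|\sum_{n\in\mathcal S}\Phi_n(ug)\Big|^2du\le\sum_{n\in\mathcal S}m_n(g).
\]
In particular $\int_{[G]}\sum_v|\Phi_v|^2\le\cE$ and $\int_{[G]}\sum_n|\Phi_n|^2\le\cE$.
\end{lem}
\begin{proof}
We may take $v=Fe_4$, so that $U_v=U$ and $\gamma$ runs over $H(F)\backslash\GL_3(F)$. The function $u\mapsto\Phi(\gamma ug)$ is a multiple of the character of $U$ given by the third row of $\gamma$. The cosets with the same third row as $\gamma$ are represented by $X(F)\gamma$, and at most $\mu(\gamma g)$ of them contribute. Now apply Parseval's identity and Cauchy--Schwarz.
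\end{proof}

\begin{lem}\label{support}
There are numbers $V$ and $V'$, with
\[
V^4\asymp\frac{YM}{q^4r^3},\qquad V'\asymp M(c/q)^{1/3},
\]
such that $\Phi_n(g)\ne0$ implies the following.
\begin{enumerate}
\item $\Ht_g(v(n))\le V$ and $\Ht_g(w(n))\le V'$.
\item Given $v(n)$, $w(n)$ and the coset $g\prod_\fp K_\fp$, there are $O(M^{O(1)})$ possibilities for $n$.
\item For $\fp\mid\fq\fr$, the matrix $n_\fp=\varpi^{-1}(g^{-1}ng)_\fp$ is integral and nonzero modulo $\varpi$, and
\[
\Phi_n(g(1+yn_\fp)k)=\overline{\psi_\fp(\varpi^{-1}y)}\,\Phi_n(gk)\qquad(y\in O,\ k\in G(\A)).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Write $\gamma g=zuh\omega$ with $\omega\in\Omega$. Then $|\det h\omega|\asymp(YrM)^{-1}$, $\|e_4\omega\|\ll(qr)^{-1}$ and $\|\omega^{-1}\,{}^te_3\|\ll cM$. This gives the bound for $v(n)$, and also
\[
\Ht_g(w(n))^4\ll\frac{c^4M^3}{Yr}\ll M^3(c/q)^{4/3}.
\]
Next, $g^{-1}ng=\omega^{-1}E_{34}\omega$. This prescribes each local norm of $g^{-1}ng$, up to bounded factors at infinity and a factor $\ell^{O(1)}$ at one prime of $\cL$. Since $v(n)$ and $w(n)$ determine $n$ up to $F^\times$, (2) follows. For $\fp\mid\fq\fr$, the matrix $(\omega^{-1}E_{34}\omega)_\fp$ is $K_\fp$-conjugate to $\varpi E_{34}$. Finally $\Phi_n((1+xn)g')=\overline{\psi(x)}\Phi_n(g')$ for all $x\in\A$ and all $g'$, which gives (3).
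\end{proof}

Our choice of parameters gives
\begin{equation}\label{sizes}
B^{19}\ll V\ll B^{20},\qquad\cE V^4\ll N^\epsilon qc^{-2}Y\le qc^{-2}N^{2+\epsilon}B.
\end{equation}
It is therefore enough to show that $|J(Y)|^2\ll N^\epsilon\cE V^4B^{-2}$.

\subsection{Removing the cusp}
If $\lambda(g)\ge B^{-2}$, let $\cV(g)$ be the set of lines with $V/B\le\Ht_g(v)\le V$. Otherwise let $\cV(g)$ be empty. By Lemma \ref{count}, $|\cV(g)|\ll V^4B^6$.

Proposition \ref{cusp} shows that $\int_{[G]}|\varphi|^2\,\#\{v:\Ht_g(v)\le T\}\ll N^\epsilon T^4$ for $0<T\le V$. In particular the region $\lambda(g)\asymp T$ has mass $O(N^\epsilon T^4)$ with respect to $|\varphi|^2$. By Lemma \ref{count},
\[
\int_{[G]}|\varphi|^2\,\#\{v\notin\cV(g):\Ht_g(v)\le V\}\ll N^\epsilon\Big(\frac{V^4}{B^4}+\sum_{\substack{T\le B^{-2}\\ \text{dyadic}}}V^4T\Big)\ll N^\epsilon V^4B^{-2}.
\]
By Cauchy--Schwarz and Lemma \ref{orth}, the lines $v\notin\cV(g)$ make an acceptable contribution to \eqref{unfold}. For the remaining lines it suffices to prove that
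\begin{equation}\label{goal}
\int_{[G]}\sum_{v,v'\in\cV(g)}\Phi_v(g)\overline{\Phi_{v'}(g)}\,dg\ll N^\epsilon\cE V^4B^{-2}.
\end{equation}
The terms with $v=v'$ contribute at most $\cE$.

\subsection{Degenerate pairs}
For a plane $P\supset v$, let $\Phi_v^P$ be the sum of the $\Phi_n$ with $v(n)=v$ and $P\subset w(n)$. We claim that
\begin{equation}\label{degen}
D:=\int_{[G]}\sum_{v\ne v'\in\cV(g)}|\Phi_v^{v+v'}|^2\ll\cE V^3B^7.
\end{equation}
The plane $P=v+v'$ has height at most $V^2$. By Lemma \ref{count} with $m=2$, it contains $O(V^2/\Ht_g(P))$ lines of height at most $V$. Let $\beta(g,v)$ be $1$ if $v\in\cV(ug)$ for some $u\in U_v(\A)$, and $0$ otherwise. Both $\beta(g,v)$ and $\Ht_g(P)$ are left $U_v(\A)$-invariant. Lemma \ref{orth} therefore gives
\[
D\ll\int_{[G]}\sum_n\beta(g,v(n))\,m_n(g)\sum_{\substack{v(n)\subset P\subset w(n)\\ \Ht_g(P)\le V^2}}\frac{V^2}{\Ht_g(P)}\,dg.
\]
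To bound the inner sum, write $v=v(n)$ and $w=w(n)$. By invariance we may assume that $v\in\cV(g)$. Then $\Ht_g(P)\gg B^{-4}$ and $\Ht_g(w)\gg B^{-6}$ by \eqref{distort}. Lemma \ref{count}, applied to the quotient $w/v$, shows that the number of such planes of height at most $T$ is
\[
\ll1+\frac{T^2}{\Ht_g(v)\Ht_g(w)}\ll1+\frac{T^2B^7}{V}.
\]
The inner sum is thus $O(V^2B^4+V^3B^7)$, and \eqref{degen} follows.

In the terms of \eqref{goal} with $v\neq v'$, replace $\Phi_v$ by $\Phi_v-\Phi_v^{v+v'}$ and $\Phi_{v'}$ by $\Phi_{v'}-\Phi_{v'}^{v+v'}$. By Cauchy--Schwarz the error is
\[
\ll D+D^{1/2}(\cE V^4B^6)^{1/2}\ll\cE V^{7/2}B^7,
\]
which is acceptable by \eqref{sizes}.

\subsection{Pairs in general position}
We are left with the products $\Phi_n\overline{\Phi_{n'}}$ for which $v\ne v'$ lie in $\cV(g)$ and
\[
v'w\ne0,\qquad vw'\ne0.
\]
Here $v,w$ belong to $n$, and $v',w'$ to $n'$. The set $\cV(g)$ is right invariant under $K_{\fq\fr}=\prod_{\fp\mid\fq\fr}K_\fp$. We may thus replace each product by
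\[
\langle\Phi_n,\Phi_{n'}\rangle_g=\int_{K_{\fq\fr}}\Phi_n(gk)\overline{\Phi_{n'}(gk)}\,dk.
\]
Write $\|\cdot\|_g$ for the corresponding norm.

Take $g$ reduced. By \eqref{distort} and Lemma \ref{support}(1), we can represent $v,v',w,w'$ by integral vectors, primitive at every prime outside $\Sigma$, with the following sizes in every embedding. The coordinates of $v$ and $v'$ are $O(M^{O(1)/d})$, and those of $w$ and $w'$ are $O(R^{1/d})$, where $R=M^{O(1)}(c/q)^{1/3}$.

The function $k\mapsto\Phi_n(gk)$ factors through the reduction of $k$ modulo $\fq\fr$. Consider the left regular representation of this finite group. By Lemma \ref{support}(3), at each $\fp\mid\fq\fr$ our function is an eigenvector of $1+\mathbf kn_\fp$, with a nontrivial character. The same holds for $n'$, and $\tr(n_\fp n'_\fp)$ is a unit unless $\fp\mid(vw')(v'w)$. Let $\nu(x)$ be the norm of the greatest common divisor of $x$ and $\fq\fr$. Lemma \ref{bessel}, applied at each prime, gives
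\begin{equation}\label{gain}
\langle\Phi_n,\Phi_{n'}\rangle_g\ll N^\epsilon\Big(\frac{\nu(v'w)\nu(vw')}{qr}\Big)^{1/2}\|\Phi_n\|_g\|\Phi_{n'}\|_g.
\end{equation}

Fix $v$ and $v'$. For a given value $x=v'w$, the vector $w$ satisfies two independent linear equations, so there are $O(R^2)$ choices for it. The integer $x$ is nonzero and is $O((M^{O(1)}R)^{1/d})$ in every embedding. An ideal of norm $a$ contains $O(M^{O(1)}R/a)$ such integers. Summing over the divisors of $\fq\fr$ and using Lemma \ref{support}(2), we find that the contributing $n$ satisfy
\[
\sum_n\nu(v'w)\ll N^\epsilon M^{O(1)}R^3\ll N^\epsilon M^{O(1)}c/q.
\]
The same bound holds for $n'$. Now sum \eqref{gain} over $n$ and $n'$ by Cauchy--Schwarz, sum over $v,v'\in\cV(g)$, and integrate over $g$. By Lemma \ref{orth} the result is
\[
\ll N^\epsilon M^{O(1)}\frac{c/q}{(qr)^{1/2}}\,\cE\ll N^\epsilon M^{O(1)}c^{2/3}q^{-7/6}\,\cE=N^\epsilon M^{O(1)}\Delta^{-1/6}\,\cE\ll N^\epsilon\cE.
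\]
This proves \eqref{goal}, and with it Proposition \ref{global}. \qed

\section{Local integrals}

We now construct vectors satisfying (i)--(iii). The place is fixed in each subsection and is dropped from the notation.

\begin{prop}\label{local}
The vectors can be chosen so that
\[
I(z,\varphi^\sharp,f)=\rho\,a(z)\,L^\Sigma(z,\Pi\times\pi),
\]
where $L^\Sigma$ omits the Euler factors in $\Sigma$ and $N^{-\epsilon}\ll\rho\,c\,q^{-1/2}\ll N^\epsilon$. The function $a(z)$ is entire and bounded on vertical strips, and $|a(z)|\gg1$ for $|z-\frac12|\le\frac14$.
\end{prop}

We shall use one identity twice. Suppose that $\Pi$ and $\psi$ are unramified and $\pi$ is ramified. Let $W^\circ$ be the normalized spherical Whittaker function of $\Pi$, and $f^\circ$ the normalized newvector of $\pi$. As $L(z,\pi)$ has degree at most one, Shintani's formula gives
\begin{equation}\label{euler}
\sum_{i\ge0}W^\circ(\diag(\varpi^i,1,1,1))\,W_{f^\circ}(\diag(\varpi^i,1))\,p^{i(2-z)}=L(z,\Pi\times\pi).
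\end{equation}

\subsection{Primes not dividing $\fq$}
Write $\psi(x)=\psi_0(\partial x)$ with $\psi_0$ unramified, taking $\partial=1$ outside $\Sigma$. Normalize $f^\circ$ by $W_{f^\circ}(\diag(\partial^{-1},1))=1$. Let $W$ be the Whittaker function of $\varphi^\circ$. For $\fp\in\Sigma$ we choose $\varphi^\circ$ in the Kirillov model as follows. The restriction of $W$ to $\GL_3$ is right $\GL_3(O)$-invariant, is supported on $\mathrm N_3\,t\,\GL_3(O)$ with $t=\diag(\partial^{-2},\partial^{-1},1)$, and has $W(t)=1$.

Let $j$ be the conductor exponent of $\pi$. Put $\tau=p^{-j}(1-p^{-2})^{-1}$ if $j\ge1$, and $\tau=1$ if $j=0$.

\begin{lem}\label{localc}
There is a vector $f$ as in \textup{(ii)} such that $\Psi(z)=\tau L(z,\Pi\times\pi)$ if $\fp\notin\Sigma$, and $\Psi(z)=\tau b|\partial|^{-3z}$ with a constant $|b|\asymp1$ if $\fp\in\Sigma$.
\end{lem}

\begin{proof}
For $j=0$ take $f=f^\circ$. Now let $j\ge1$. Let $K_1(\varpi^j)\subset\GL_2(O)$ be the group of matrices with bottom row congruent to $(0,1)$ modulo $\varpi^j$. For $y\in O$ put
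\[
A_y=\int_{\GL_2(O)}\psi_0(y\varpi^{-j}k_{22})\pi(k)\,dk.
\]
The image of $A_1$ is fixed by $K_1(\varpi^j)$, so it lies in $\mathbb Cf^\circ$. For $y\in\varpi O$ the image of $A_y$ is fixed by $K_1(\varpi^{j-1})$, so $A_y=0$.

A change of variables gives
\[
A_1A_1^*=\frac1{p^{2j}(1-p^{-2})}\sum_x\int_{\GL_2(O)}\psi_0((e_2k-e_2)x)\pi(k)\,dk,
\]
where $x$ runs over the columns in $(\varpi^{-j}O/O)^2$ not killed by $\varpi^{j-1}$. For the other columns the integral vanishes, by the argument just used for $A_y$. We may therefore sum over all $x$, and obtain
\[
A_1A_1^*=(1-p^{-2})^{-1}\int_{K_1(\varpi^j)}\pi(k)\,dk.
\]
Hence $A_1A_1^*f^\circ=\tau^2f^\circ$. The vector $f=\tau^{-1}A_1^*f^\circ$ satisfies (ii), and $A_1f=\tau f^\circ$.

For $h\in H$ we have $W(hg_\fp)=\psi(\varpi^{-j}h_{22})W(h)$. Write $h=\diag(y_1,y_2)k$. On the support of $W$ we have $\partial y_2\in O$, and the integral over $k$ replaces $f$ by $A_{\partial y_2}f$. Only $y_2=\partial^{-1}$ survives, up to units. For $\fp\notin\Sigma$ we conclude by \eqref{euler}. For $\fp\in\Sigma$ the single term $h=\diag(\partial^{-2},\partial^{-1})$ remains.
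\end{proof}

\subsection{Primes dividing $\fq$}
Here $\pi$ has conductor exponent $1$ and unramified central character, and $f=f^\circ$. For a lattice $\Lambda=O^4g^{-1}$ put $\varphi[\Lambda]=\Pi(g)\varphi^\circ$.

Let $\bar e_1,\dots,\bar e_4$ be the images of $e_1,e_2,\varpi^{-1}e_3,\varpi^{-1}e_4$ in $\Lambda_2/\varpi\Lambda_2$. For a plane $Q$ in this space, let $\Lambda_Q\subset\Lambda_2$ be its preimage. Thus $\Lambda_0=\Lambda_{Q_0}$ with $Q_0=\langle\bar e_2,\bar e_4\rangle$. Summing over lines $l$ and planes $Q$, put
\[
\varphi'=\sum_{l\subset Q_0}\sum_{Q\supset l}\varphi[\Lambda_Q].
\]
Let $\varphi''$ be the component of $\varphi'$ orthogonal to $\varphi[\Lambda_2]$, and set $\varphi^\sharp=p^{-3/2}\varphi''$. This vector is fixed by $C_\fp$.

\begin{lem}\label{localq}
We have $\|\varphi^\sharp\|\ll\|\varphi^\circ\|$ and $\Psi(z)=p^{3/2}(p+1)^{-1}L(z,\Pi\times\pi)$.
\end{lem}

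\begin{proof}
Scale the inner product so that $\|\varphi^\circ\|=1$. Under the stabilizer of $\Lambda_2$, the functions on the set of planes split into three inequivalent irreducible representations, the first of which is trivial. The operator $\delta_{Q'}\mapsto\sum_{l\subset Q'}\sum_{Q\supset l}\delta_Q$ acts on them by $(p+1)(p^2+p+1)$, $p^2+p$ and $0$. Let $\varphi[\Lambda_0]=\varphi_0+\varphi_1+\varphi_2$ be the corresponding orthogonal decomposition. Then $\varphi_0$ is a multiple of $\varphi[\Lambda_2]$, and $\varphi''=(p^2+p)\varphi_1$. Moreover
\[
(p^2+p)\|\varphi_1\|^2\le\langle\varphi',\varphi[\Lambda_0]\rangle=p+1+p(p+1)^2\sigma,
\]
where $\sigma$ is the inner product of the vectors attached to two distinct sublattices of index $p$ in a lattice. There are $p'=p^3+p^2+p+1$ such sublattices, and the sum of their vectors has squared norm
\[
p'+p'(p'-1)\sigma=p^3|a_\fp|^2\ll p^4.
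\]
Hence $\sigma\le O(p^{-2})$ and $\|\varphi''\|^2\ll p^3$. This proves the first claim.

For the second, consider any lattice $\Lambda$, and let $\bar\Lambda$ be its image modulo $e_4$. Suppose that $\bar\Lambda$ is the direct sum of a lattice in the span of $e_1,e_2$ and a lattice in the span of $e_3$. Then $\Lambda=O^4g^{-1}$ with $g=u\diag(h_0,y_3,y_4)$, where $u\in U$ and $h_0\in\GL_2$. The function
\[
h\mapsto W^\circ(hg)=\psi(u_3)W^\circ(\diag(hh_0,y_3,y_4))
\]
is right invariant under a conjugate of $\GL_2(O)$. Since $\pi$ is ramified, $\varphi[\Lambda]$ contributes nothing to $\Psi$. This applies to $\Lambda_2$, and to $\Lambda_Q$ whenever $Q$ contains a vector $\bar e_3+y\bar e_4$.

If $Q\cap\langle\bar e_3,\bar e_4\rangle=\langle\bar e_4\rangle$, then $\Lambda_Q=O^4g^{-1}$ with $g\in UX\diag(h_0,1,\varpi)$. In this case $W^\circ(hg)=0$ for all $h\in H$, by the support of $W^\circ$.

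There remain the planes transversal to $\langle\bar e_3,\bar e_4\rangle$ that meet $Q_0$. Each occurs once in $\varphi'$, and they correspond to
\[
g=1+x_1E_{13}+u_1E_{14}+u_2E_{24},\qquad x_1,u_1,u_2\in\varpi^{-1}O/O.
\]
The sum of the values $W^\circ(hg)=\psi(h_{21}x_1)W^\circ(h)$ is $p^3W^\circ(h)$ if $h_{21}\in\varpi O$, and is $0$ otherwise. Write $h=\diag(y_1,y_2)k$, where $y_2\in O$ on the support. If $y_2\in\varpi O$, there is no condition on $k$, and the integral over $k$ annihilates $f^\circ$. If $y_2$ is a unit, then $k$ runs over the Iwahori subgroup, which fixes $f^\circ$ and has volume $(p+1)^{-1}$. We conclude by \eqref{euler}.
\end{proof}

\subsection{Archimedean places}
Let $f$ be a fixed test function in the Kirillov model, with $W_f(1)=1$. The derivatives of $W_f$ near the identity are bounded in terms of the archimedean conductor of $\pi$ \cite[\S3.2]{MV}. So there is a neighbourhood of the identity, depending only on our bound for that conductor, on which
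\[
\big|W_f(h)|\det h|^{z-1}-1\big|\le\tfrac12\qquad\text{for }|z-\tfrac12|\le\tfrac14.
\]
Every smooth $\psi$-equivariant function on $\GL_3$ with compact support modulo $\mathrm N_3$ is the restriction of a Whittaker function of $\Pi$ \cite{Jac,Kem}. Fix a small transversal to $\mathrm N_2$ inside the above neighbourhood. Choose $\varphi^\sharp$ so that its Whittaker function on $H$ is the equivariant extension of a nonzero, non-negative bump function on this transversal. Then $\Psi(z)$ is entire, bounded on vertical strips, and $\gg1$ in absolute value for $|z-\frac12|\le\frac14$.

Together with Lemmas \ref{localc} and \ref{localq}, this proves Proposition \ref{local}. \qed

\section{Conclusion}

\begin{theo}\label{thmmain}
There is an absolute constant $\delta>0$ with the following property. Let $\Pi$ and $\pi$ be unitary cuspidal automorphic representations of $\GL_4(\A)$ and $\GL_2(\A)$. Suppose that $\pi$ has conductor $\fc\fq$, of norm $N$, where $\fq$ is squarefree and prime to $\fc$, and that the central character of $\pi$ is unramified at $\fq$. If the norm $q$ of $\fq$ satisfies $N^{4/11}\le q\le N^{1/2}$, then
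\[
L(\tfrac12+it,\Pi\times\pi)\ll N^{1+\epsilon}(N^4/q^{11})^\delta.
\]
The implied constant depends on $F$, $\Pi$, $\epsilon$, and on upper bounds for $|t|$ and the archimedean conductor of $\pi$.
\end{theo}

\begin{proof}
Twisting $\pi$, we may take $t=0$. Moving the primes of $\Sigma$ from $\fq$ to $\fc$ changes $q$ by a bounded factor. The conductor of $\Pi\times\pi$ has norm $O(N^4)$ by \cite{BH}, and the convexity bound holds unconditionally by \cite{Li}. We may therefore assume that $B=(q^{11}/N^4)^{\delta_0}\ge N^\epsilon$.

Let $\tilde\alpha(z)=\int\alpha(y)y^{-z}d^\times y$. By \eqref{RS} and Proposition \ref{local},
\begin{equation}\label{mellin}
\int_0^\infty J(Y)Y^{1/2-z}d^\times Y=\tilde\alpha(z-\tfrac12)\,\rho\,a(z)L^\Sigma(z,\Pi\times\pi).
\end{equation}
Mellin inversion on the lines $\Re z=1+\epsilon$ and $\Re z=-\epsilon$, with the convexity bound, gives
\[
J(Y)\ll\rho N^{O(\epsilon)}\min(Y^{1/2+\epsilon},N^2Y^{-1/2-\epsilon}).
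\]
Insert this in \eqref{mellin} outside the range $N^2/B\le Y\le N^2B$, and use Proposition \ref{global} inside it. For $|z-\frac12|\le\epsilon$ we obtain
\[
L^\Sigma(z,\Pi\times\pi)\ll N^{1+O(\epsilon)}B^{-1/2}.
\]
The omitted Euler factors form a product of at most $8|\Sigma|$ terms $(1-\beta p^{-z})^{-1}$. We can choose a circle about $\frac12$, of radius at most $\epsilon$, at distance $\gg\epsilon$ from all their poles. On it they are $O(1)$. Since $L(z,\Pi\times\pi)$ is entire, the maximum principle gives the theorem with $\delta=\delta_0/2$.
\end{proof}

\begin{cor}\label{cortriple}
Let $\pi_1,\pi_2$ be fixed unitary cuspidal representations of $\GL_2(\A)$, and let $\pi_3$ satisfy the hypotheses on $\pi$ in Theorem \ref{thmmain}. Then \eqref{main} holds.
\end{cor}

\begin{proof}
By \cite{Ram}, $\Pi=\pi_1\boxtimes\pi_2$ is automorphic on $\GL_4$, and the triple product $L$-function is $L(z,\Pi\times\pi_3)$. If $\Pi$ is cuspidal, apply Theorem \ref{thmmain}. Otherwise $\Pi$ is an isobaric sum with a cuspidal summand on $\GL_1$ or $\GL_2$. For that summand, Theorems 1.1 and 1.2 of \cite{MV} save an absolute power of $N$ over convexity. For the other summands we use convexity. Since $q^{11}/N^4\le N^{3/2}$, this gives \eqref{main} after decreasing $\delta$.
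\end{proof}

\begin{cor}\label{corprime}
Fix a quadratic extension $E/F$ with character $\xi$, a unitary Hecke character $\chi$ of $E$, and a unitary cuspidal representation $\Pi$ of $\GL_4(\A)$. Let $\pi$ have squarefree conductor $\fn$ of norm $N$, for example a prime. Assume that all primes of $\fn$ split in $E$, and that the central character of $\pi$ is unramified at them. Then the base changes to $E$ satisfy
\[
L(\tfrac12+it,(\Pi_E\otimes\chi)\times\pi_E)\ll N^{2-\delta}
\]
with an absolute $\delta>0$. In particular
\[
L(\tfrac12+it,\Pi\times\pi)\,L(\tfrac12+it,\Pi\times\pi\otimes\xi)\ll N^{2-\delta}.
\]
\end{cor}

\begin{proof}
We may assume $N>1$. Then $\pi_E$ has a twisted Steinberg component, so it is cuspidal. Its conductor is $\fq\bar\fq$, where $\fq$ contains one prime above each prime of $\fn$. Thus $q=N$, and the conductor has norm $N^2$. By \cite{AC}, $\Pi_E$ is either cuspidal or a sum of two cuspidal representations of $\GL_2$. In the first case apply Theorem \ref{thmmain} over $E$, and in the second apply \cite[Theorem 1.2]{MV}. Taking $\chi=1$ gives the last assertion.
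\end{proof}

\begin{rem}
When $\Pi=\pi_1\boxtimes\pi_2$, the first bound in Corollary \ref{corprime} is a subconvexity bound for the degree $16$ product of $\pi_1$, $\pi_2$, $\pi$ and the dihedral representation attached to $\chi$. The second bound limits the possible failure of subconvexity at a prime conductor $\fn$. Among any three quadratic characters unramified at $\fn$, two agree at $\fn$. So in a fixed finite set of quadratic characters, all but at most two give twists of $\Pi\times\pi$ whose $L$-value is $O(N^{1-\delta/2})$.
\end{rem}

\appendix
\section{Bound for the mass near the cusps}

We prove Proposition \ref{cusp}. Let $\sigma$ be the representation containing $\phi$. The sum $\sum_v\Ht_g(v)^{-mz}$ is the spherical mirabolic Eisenstein series, which has a constant residue at $z=1$. By \cite{JS}, for $\Re z>1$ its integral against $|\phi|^2$ is a constant times the product, over all places, of
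\[
Z_v(z)=\int_{K_v}\int_{\mathrm N_{m-1}(F_v)\backslash\GL_{m-1}(F_v)}|W_{\phi_v}(\diag(h,1)k)|^2|\det h|^{z-1}\,dh\,dk.
\]
Here $K_v$ is the standard maximal compact subgroup of $\GL_m(F_v)$, and we treat the archimedean places together. These integrals converge at $z=1$.

Let $T$ consist of $\Sigma$ and the primes dividing the level of $\phi$. Outside $T$ we have $Z_v(z)=L_v(z,\sigma\times\tilde\sigma)/\zeta_v(mz)$. Comparing the value at $z=1+\epsilon$ with the residue at $z=1$, we see that the integral to be estimated is
\[
\ll\|\phi\|^2\,\frac{L^T(1+\epsilon,\sigma\times\tilde\sigma)}{\operatorname{Res}_{z=1}L^T(z,\sigma\times\tilde\sigma)}\prod_{v\in T}\frac{Z_v(1+\epsilon)}{Z_v(1)}.
\]

By \cite{LRS}, each omitted finite Euler factor is $O(1)$ at $z=1$. The ratio of $L$-values is therefore $O(N^\epsilon)$. For $\sigma=\Pi$ this holds because $\Pi$ is fixed. For $\sigma=\pi$ it follows from the upper bound of \cite{Li} and the lower bound $L(1,\mathrm{Ad}\,\pi)\gg N^{-\epsilon}$ of \cite{HL}; see \cite{MV} for number fields.

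Suppose that $\phi_\fp$ is fixed by the principal congruence subgroup of level $\fp^j$. This subgroup is normal in $K_\fp$. Hence, on the support of the integrand, the ratios of consecutive Iwasawa coordinates of $\diag(h,1)$ have absolute value at most $p^j|\partial|^{-1}$, with $\partial$ as in Section 4.1. It follows that
\[
Z_\fp(1+\epsilon)\le(p^j|\partial|^{-1})^{\epsilon m(m-1)/2}Z_\fp(1).
\]
At infinity the ratio is $O(1)$. This is clear for $m=4$, where the vector is fixed. For $m=2$ it follows from the rapid decay of Whittaker functions, which is uniform because the Sobolev norms of $\phi_\infty$ are bounded \cite[\S3.2]{MV}. Multiplying these estimates proves the proposition. \qed

\end{document}
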